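\documentclass[a4paper,12pt]{article}

\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ntt}[thm]{Notation}
\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\tH}{\widetilde H}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\NN}{\mathbb{N}}
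\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{LIMITS OF THE JUMPING NUMBERS OF IDEALS ON SMOOTH VARIETIES}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\thispagestyle{empty}
\tableofcontents
\newpage

\section{Introduction}

Let $\fa$ be a nonzero proper ideal in the local ring of a point on a smooth complex variety. Its multiplier ideals $\cJ(\fa^c)$ shrink as $c$ grows, and they change only along a discrete sequence of rational numbers $\xi_1<\xi_2<\cdots$, the jumping numbers of $\fa$. The general theory can be found in \cite{Lz} and \cite{ELSV}. A basic problem is to understand which sets $\cH_\fa=\{\xi_1,\xi_2,\dots\}$ occur. For the log canonical threshold $\xi_1$ there are general answers. In a fixed dimension these thresholds satisfy the ascending chain condition \cite{dFEM}, and their limit points are rational \cite{dFM}, \cite{Ko}. For the whole sequence there are formulas and algorithms covering particular classes, such as monomial ideals \cite{Ho} and ideals in dimension two \cite{J}, \cite{ST}, \cite{Tu}, \cite{AAD}.

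J\"arvilehto's formula for a simple complete ideal in dimension two \cite[Section 8]{J} shows how the whole set moves when the ideal varies. If the point basis is $(4,2,2,\dots,2,1,1)$, for instance, it gives
\[
\cH_\fa=\left\{\frac5{12}+\frac m2\ \middle|\ m\in\NN\right\}\cup
\left\{\frac{s+1}2+\frac{t+1}b\ \middle|\ s,t\in\NN\right\},
\]
where $b\ge13$ is odd and grows with the length of the point basis. As $b\to\infty$, these sets converge to $\{5/12\}\cup[1/2,\infty)$. The limit consists of intervals with rational endpoints, and no member of the sequence sticks out of it. The aim of this paper is to show that arbitrary ideals behave in this way in every dimension.

Here are the precise results. Closed sets $A_i\subset\RR$ are said to \emph{converge} to a closed set $S$ if $\dist(\gamma,A_i)\to\dist(\gamma,S)$ in $[0,\infty]$ for every $\gamma\in\RR$. Every sequence of closed sets has a convergent subsequence, since the distance functions are $1$-Lipschitz. Our main result, Theorem \ref{main}, is the following.
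\begin{quote}\itshape
Let $\fa_1,\fa_2,\dots$ be ideals as above, on smooth varieties of a fixed dimension $n$, such that $\cH_{\fa_i}$ converges to $S$. Then $S$ is a locally finite union of closed intervals with rational endpoints, and
\[
\cH_{\fa_i}\subset S\quad\text{for all but finitely many }i.
\]
\end{quote}
An interval may be a point or a half-line. No bound is imposed on the ideals, and their zero sets may have any dimension.

Several uniform statements in dimension $n$ follow. For every $k$, the $k$-th jumping numbers satisfy the ascending chain condition and have rational limit points (Corollary \ref{acc}). The case $k=1$ is the content of the theorems quoted above, for which we obtain a new proof. At the other end of a gap the opposite condition holds: the largest jumping numbers below a given real number satisfy the descending chain condition (Corollary \ref{dcc}). A jumping number at distance at least $\delta$ from all the others has a denominator bounded in terms of $n$ and $\delta$ (Corollary \ref{denom}). Thus a lower bound for $\xi_2-\xi_1$ leaves only finitely many possibilities for the log canonical threshold. For ideals of finite colength, a limit that is not discrete is a finite set together with a half-line, as in the example above (Corollary \ref{primary}).

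We deduce the main result from Theorem \ref{hyp}, which is the same statement, on bounded intervals, for the jumping numbers of the microlocal $V$-filtration of a hypersurface. It applies in particular to the Hodge spectrum of isolated singularities (Corollary \ref{spec}).

The proof compares a function $f$ with its restriction to a general hyperplane $h=0$. We twist the logarithmic forms on a resolution by $f^ch^\sigma$ and follow the jumps in the $(c,\sigma)$-plane. They take place along line segments, called walls, which carry nonnegative multiplicities (Proposition \ref{pure}). A wall of positive multiplicity has its slope prescribed by a polar quotient of $f$ (Proposition \ref{polar}). Along a sequence of functions the polar quotients separate into a bounded part and a part tending to infinity (Proposition \ref{separate}). Walls of the first kind can change their multiplicity only at heights with bounded denominators. Walls of the second kind are almost horizontal, and where they occur they fill an interval with jumping numbers. Section \ref{keysec} turns this picture into an induction on the dimension.

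We owe several ingredients to earlier work. Passing to a formal power series by an ultraproduct is the method of de Fernex and Musta\c t\u a \cite{dFM}; see also Koll\'ar's generic limits \cite{Ko}. Polar quotients come from the work of L\^e and Teissier (see \cite{Te}), and their relation to resolutions and to Hodge theory was studied by Steenbrink and Zucker \cite{SZ}. Loeser \cite{Lo} and Dirks and Musta\c t\u a \cite{DM} used them to compare the first exponents of $f$ and of a hyperplane section. Walls for several functions appear in Libgober's work \cite{Li} and in the multivariate $V$-filtrations of Davis and Yang \cite{DY}. The limits studied in \cite{KS}, \cite{AS} and \cite{AAG} are of another kind: they concern the normalized counting measure of the spectrum, which does not see individual jumping numbers. Unlike those of \cite{J}, our arguments need characteristic zero. They give no explicit constants.

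\section{Preliminaries on jumping numbers}

All varieties are complex, and $\NN$ contains $0$. We work near a closed point $o$ of a smooth irreducible variety $X$ of dimension $n$, and write $\fm$ for the ideal of $o$. We take $X$ affine and shrink it around $o$ whenever convenient. By an \emph{ideal} we mean a nonzero ideal contained in $\fm$, and its jumping numbers are those at $o$. A \emph{germ} of dimension $n$ is a nonzero function $f\in\fm$. We use the following facts from \cite[Section 1]{ELSV} and \cite[Proposition 9.2.28]{Lz}.

\begin{prop}\label{basic}
Let $\fa$ be an ideal.
\begin{itemize}
\item[i)] We have $\xi_1\le n$. If $\xi\in\cH_\fa$, then $\xi+1\in\cH_\fa$, and the converse holds for $\xi>n-1$.
\item[ii)] If $f$ is a general linear combination of generators of $\fa^M$, then $\cJ(f^{c/M})=\cJ(\fa^c)$ for $0<c<M$.
\end{itemize}
\end{prop}

Let $f$ be a germ. Let $B_f=\bigoplus_{i\ge0}\cO_X\partial_\tau^i\delta$ be the direct image of $\cO_X$ under the graph embedding of $f$. It carries the Kashiwara--Malgrange filtration $V$ and the filtration $F_pB_f=\bigoplus_{i\le p}\cO_X\partial_\tau^i\delta$. For $p\in\NN$ and $0<c\le1$, let $\widetilde V^{p+c}\subset\cO_X$ consist of the coefficients of $\partial_\tau^p\delta$ in the sections of $F_pB_f\cap V^cB_f$. These ideals form a discrete decreasing family, the microlocal $V$-filtration \cite{Sa}. They are also called higher multiplier ideals \cite{SY}.

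\begin{ntt}
We write $\cV_f$ for the set of $\alpha>0$ such that $\gr_{\widetilde V}^\alpha\cO_X$ is nonzero at $o$.
\end{ntt}

By \cite{BS} we have $\widetilde V^c=\cJ(f^{c-\varepsilon})$ for $0<c\le1$ and small $\varepsilon>0$. Hence
\begin{equation}\label{VH}
\cV_f\cap(0,1)=\cH_{(f)}\cap(0,1).
\end{equation}
For $0<c<1$ put $\psi_c=\gr_V^cB_f$, with the filtration induced by $F$. This is a $\mathcal D_X$-module supported on $f=0$, and $\gr_{\widetilde V}^{p+c}\cO_X=\gr^F_p\psi_c$.

A \emph{resolution} of $f$ is a projective morphism $\pi:Y\to X$ from a smooth variety which is an isomorphism over $f\ne0$, and for which
\[
D:=\dv(f\circ\pi)=\sum_ka_kE_k
\]
has simple normal crossing support. We shrink $X$ so that $f$ has no critical points with $f\neq0$. Then $d\log f$ is a nowhere vanishing section of $\Omega^1_Y(\log D_{\rm red})$. Let $\cQ_0$ be the quotient bundle, of rank $n-1$. For $0<c\le c'<1$ set
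\[
\cR_0^j=\bigwedge\nolimits^{n-1-j}\cQ_0,\qquad
\cM_{c,c'}=\cO_Y(-\lceil cD\rceil)/\cO_Y(-\lceil c'D\rceil),
\]
\[
K^j_{c,c'}(f)=R\pi_*(\cR_0^j\otimes\cM_{c,c'}),\qquad K^j_c(f)=K^j_{c,c+\varepsilon}(f)\quad(0<\varepsilon\ll1).
\]
These vanish unless $0\le j\le n-1$. The complex $K^j_{c,c'}(f)$ is an iterated extension of the complexes $K^j_u(f)$ with $c\le u<c'$. It equals $K^j_u(f)$ when $c<u<c'$ and both $c$ and $c'$ are close to $u$.

We quote two theorems. The first is the description of nearby cycles by relative logarithmic forms. It goes back to Steenbrink \cite{St}, and we use the form given by Chen and Musta\c t\u a \cite[Sections 2 and 4]{CM}.

\begin{thm}\label{nearby}
For $0<c<1$, the complex $K^j_c(f)$ is isomorphic in the derived category, up to a shift, to the graded de Rham complex
\[
\cdots\to\Omega_X^{n-2}\otimes\gr^F_{j-2}\psi_c\to\Omega_X^{n-1}\otimes\gr^F_{j-1}\psi_c\to\Omega^n_X\otimes\gr^F_j\psi_c .
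\]
\end{thm}

The second is due to Musta\c t\u a and Popa \cite[Corollary C]{MP}.

\begin{thm}\label{vanishing}
Let $\Delta$ be an effective $\mathbb Q$-divisor on $X$, and let $\pi:Y\to X$ be a log resolution of $(X,\Delta)$ that is an isomorphism outside the support of $\Delta$. With $E=(\pi^*\Delta)_{\rm red}$ we have
\[
R^i\pi_*\bigl(\Omega^r_Y(\log E)\otimes\cO_Y(-\lceil\pi^*\Delta\rceil)\bigr)=0\quad\text{for }i+r>n.
\]
\end{thm}

\begin{prop}\label{crit}
Let $p\in\NN$ and $0<c<1$. Then $p+c\in\cV_f$ if and only if $K^j_c(f)$ is nonzero at $o$ for some $j\le p$.
\end{prop}

\begin{proof}
By Theorem \ref{nearby} and induction on $p$, the complexes $K^j_c(f)$ with $j\le p$ all vanish at $o$ exactly when $F_p\psi_c$ does. If $\gr^F_p\psi_c=0$ near $o$, then $F_p\psi_c=F_{p-1}\psi_c$ is an $\cO_X$-coherent $\mathcal D_X$-module there. It is therefore locally free, and so it is zero, being supported on $f=0$. Hence $F_p\psi_c$ and $\gr^F_p\psi_c$ vanish at the same points.
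\end{proof}

Only finitely many of the $K^j_c(f)$ are nonzero. We shrink $X$ so that every irreducible component of their supports contains $o$. Then a nonintegral jumping number of $f$ at any point of $X$ belongs to $\cV_f$.

\begin{defn}
A nonintegral number $p+c\in\cV_f$ is \emph{punctual} if $K^j_c(f)$ is supported at $o$ for every $j\le p$.
\end{defn}

Suppose that $n\ge2$. Let $H\subset X$ be a smooth hypersurface with $f_H:=f|_H\ne0$. Assume that its strict transform $\tH$ is smooth and that $E:=D_{\rm red}+\tH$ has simple normal crossings. Then $\tH\to H$ is a resolution of $f_H$. Remove from $X$ the fibres of $f$ over the nonzero critical values of $f_H$. We get vector bundles
\[
\cQ=\Omega^1_Y(\log E)/\cO_Y\,d\log f,\qquad \cR^j=\bigwedge\nolimits^{n-1-j}\cQ,
\]
and $\cQ$ has rank $n-1$.

\begin{lem}\label{sections}
There are distinguished triangles
\begin{gather}
R\pi_*\bigl(\cR^j(-\tH)\otimes\cM_{c,c'}\bigr)\to K^j_{c,c'}(f)\to K^{j-1}_{c,c'}(f_H)\to,\label{left}\\
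K^j_{c,c'}(f)\to R\pi_*\bigl(\cR^j\otimes\cM_{c,c'}\bigr)\to K^j_{c,c'}(f_H)\to,\label{right}
\end{gather}
whose first arrows are induced by the inclusions $\cR^j(-\tH)\subset\cR_0^j\subset\cR^j$. If $\pi^*H=\tH$ over a neighbourhood of a point $y\in H$, then $f$ and $f_H$ have the same nonintegral jumping numbers at $y$.
\end{lem}

\begin{proof}
Let $\cR_H^j$ be the analogue of $\cR^j_0$ on $\tH$, an exterior power of degree $n-2-j$. If $z$ is a local equation of $\tH$, then $d\log f$ and $dz$ are part of a local basis of $\Omega_Y^1(\log D_{\rm red})$ along $\tH$. Restriction and residue therefore give exact sequences
\begin{gather*}
0\to\cR^j(-\tH)\to\cR^j_0\to\cR_H^{j-1}\to0,\qquad
0\to\cR^j_0\to\cR^j\to\cR^j_H\to0,\\
0\to\cR^j_H\otimes\cO_Y(-\tH)\to\cR^j_0|_{\tH}\to\cR_H^{j-1}\to0 .
\end{gather*}
They remain exact after tensoring with $\cM_{c,c'}$, because $\tH$ is not a component of $D$. The first two yield the triangles. Near $y$, the third yields a triangle
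\[
K^j_c(f_H)\to K^j_c(f)\otimes^L\cO_H\to K^{j-1}_c(f_H)\to .
\]
By Nakayama's lemma and induction on $j$, the $K^j_c(f)$ with $j\le p$ all vanish at $y$ if and only if the $K^j_c(f_H)$ with $j\le p$ do. Now apply Proposition \ref{crit}.
\end{proof}

\begin{cor}\label{slice}
If $\alpha\in\cV_f\smallsetminus\ZZ$ is not punctual, then there is a germ $g$ of dimension $n-1$ with $\alpha\in\cV_g\smallsetminus\ZZ\subset\cV_f$.
\end{cor}

\begin{proof}
The points at which $\alpha$ is a jumping number form a closed set of positive dimension. A general hyperplane section $H$ of the affine variety $X$ meets this set in a point $y$. By Bertini's theorem, Lemma \ref{sections} applies at $y$. Take for $g$ the germ of $f_H$ at $y$.
\end{proof}

\section{Walls and their multiplicities}

In this section and the next two we assume $n\ge2$, and we fix coordinates $x_1,\dots,x_n$ whose only common zero is $o$. We consider only resolutions on which $\fm$ becomes invertible, and write
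\[
\fm\cO_Y=\cO_Y(-Z),\qquad Z=\sum_kb_kE_k .
\]
Thus $b_k>0$ exactly when $E_k$ lies over $o$, and then $E_k$ is projective. The \emph{ratio} of $E_k$ is $q_k=a_k/b_k\in(0,\infty]$.

A linear form $h$ in the coordinates, with zero set $H$, is \emph{general} for $\pi$ if $\dv(h\circ\pi)=Z+\tH$ and $H$ satisfies the assumptions made before Lemma \ref{sections}. By Bertini's theorem this holds on a dense open set of linear forms. Fix such an $h$. For $P=(c,\sigma)\in\RR^2$ put
\[
\cL(P)=\cO_Y\bigl(-\lceil cD+\sigma(Z+\tH)\rceil\bigr).
\]

\begin{defn}
The \emph{walls} of $E_k$ are the lines $a_kc+b_k\sigma=m$ with $m\in\ZZ$, and they are said to have ratio $q_k$. The walls of $\tH$ are the lines $\sigma=m$. A point is \emph{regular} if it lies on no wall, and \emph{simple} if exactly one line through it is a wall.
\end{defn}

The sheaf $\cL(P)$ is locally constant on the set of regular points. It decreases as $P$ grows in the coordinatewise order. For regular points $P\le P'$ define
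\[
C^j(P,P')=R\pi_*\bigl(\cR^j\otimes\cL(P)/\cL(P')\bigr).
\]

\begin{prop}\label{pure}
If $C^j(P,P')$ is supported at $o$, then its cohomology is concentrated in degree $j$.
\end{prop}

\begin{proof}
We first show that for every regular $P$ and every $j$,
\begin{equation}\label{van}
R^i\pi_*(\cR^j\otimes\cL(P))=0\quad\text{for }i>j.
\end{equation}
Translation by $\ZZ^2$ does not change the isomorphism class of $\cL(P)$. So we may assume that $c$ and $\sigma$ are positive and rational. Wedging with $d\log f$ gives an exact sequence
\[
0\to\cR^j\to\Omega_Y^{n-j}(\log E)\to\cR^{j-1}\to0,
\]
where $\cR^{-1}=0$. Now (\ref{van}) follows by induction on $j$ from Theorem \ref{vanishing}, applied to $\Delta=c\dv(f)+\sigma H$. In particular, $C^j(P,P')$ has no cohomology above degree $j$.

We have $\det\cQ=\omega_Y(E)$. Since $P$ is regular, we also have $\cL(P)^{-1}(-E)=\cL(-P)$. Therefore
\[
\mathcal Hom(\cR^j\otimes\cL(P),\omega_Y)=\cR^{n-1-j}\otimes\cL(-P),
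\]
and likewise for $P'$. Grothendieck duality gives
\[
R\mathcal Hom\bigl(C^j(P,P'),\omega_X\bigr)\simeq C^{n-1-j}(-P',-P)[-1].
\]
If $C^j(P,P')$ is supported at $o$, its cohomology in degree $i$ is thus dual to that of $C^{n-1-j}(-P',-P)$ in degree $n-1-i$. The latter vanishes for $i<j$ by the first paragraph.
\end{proof}

\begin{defn}\label{mult}
Let $P_0$ be a simple point on a wall of finite ratio, and let $G$ be the reduced sum of the $E_k$ that have this wall. The \emph{multiplicity} of the wall at $P_0$, at level $j$, is
\[
m^j(P_0)=(-1)^j\chi\bigl(G,\cR^j\otimes\cL(P_0)|_G\bigr).
\]
\end{defn}

If $P\le P'$ are close to $P_0$ and on opposite sides of the wall, then $\cL(P)/\cL(P')=\cL(P_0)|_G$. This sheaf is supported over $o$. By Proposition \ref{pure}, $m^j(P_0)$ is the length of the only cohomology module of $C^j(P,P')$. Hence
\[
m^j(P_0)\ge0 .
\]
The multiplicity is locally constant along the simple points of the wall.

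We shall need resolutions whose part of small ratio is bounded independently of $f$.

\begin{lem}\label{adapted}
For every integer $\Lambda\ge1$ there is an integer $B=B(n,\Lambda)$ such that every germ of dimension $n$ has a resolution with the following property: if $E_l$ equals or meets a component of ratio less than $\Lambda$, then $a_l\le B$ and $b_l\le B$.
\end{lem}

We call such a resolution \emph{$\Lambda$-adapted}.

\begin{proof}
The ideal $\fb=(f)+\fm^\Lambda$ is the pull-back, under the coordinates, of an ideal on $\mathbb A^n$ determined by a polynomial of degree less than $\Lambda$. These polynomials form a variety. By resolution of singularities, generic smoothness and Noetherian induction, the ideals $\fm\fb$ have log resolutions belonging to finitely many families. So there is a log resolution $Y_0\to X$ of $\fm\fb$, an isomorphism outside $o$, such that $\fm\cO_{Y_0}=\cO(-Z_0)$ and the coefficients of $Z_0$ are at most some $B_0=B_0(n,\Lambda)$.

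Write $\fb\cO_{Y_0}=\cO(-T)$ and $f\cO_{Y_0}=\fr\cdot\cO(-T)$. Then $T\le\Lambda Z_0$ and $\fr+\cO(T-\Lambda Z_0)=\cO_{Y_0}$. The zero set of $\fr$ is therefore disjoint from the support of $\Lambda Z_0-T$. Blowing up centres over the zero set of $\fr$, we obtain a resolution $Y\to Y_0$ of $f$.

If $a_k<\Lambda b_k$, then $\ord_{E_k}\fb<\Lambda b_k$, so the image of $E_k$ in $Y_0$ lies in the support of $\Lambda Z_0-T$. Near that support, $Y\to Y_0$ is an isomorphism and $D=T$. Thus $B=\Lambda B_0$ will do.
\end{proof}

\section{On polar quotients}

\begin{defn}
A \emph{polar quotient} of $(f,h)$ is a number $\ord_\phi(f)/\ord_\phi(\fm)$, where $\phi$ is a formal arc centred at $o$, not contained in $f=0$, along which all coefficients of $df\wedge dh$ vanish.
\end{defn}

\begin{rem}
For a plane branch and a general $h$, Merle's theorem \cite{Me} gives one polar quotient for each characteristic pair. These pairs also index the pieces of the formula for the jumping numbers of the branch in \cite[Section 9]{J}. The next proposition is our substitute for that decomposition in higher dimensions.
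\end{rem}

\begin{prop}\label{polar}
Suppose that $q<\infty$ is not a polar quotient of $(f,h)$. Then every wall of ratio $q$ has multiplicity zero, at every level, at all its simple points with $0<\sigma<1$.
\end{prop}

\begin{proof}
For $E_k$ over $o$, put $d_k=\deg c_{n-1}(\cQ|_{E_k})$. The Riemann--Roch theorem gives
\[
\sum_j(-1)^j\chi(E_k,\cR^j\otimes\mathcal N)=d_k
\]
for every line bundle $\mathcal N$ on $E_k$. In Definition \ref{mult}, the sheaf $\cL(P_0)|_G$ has a filtration whose quotients are line bundles on the components of $G$. Hence $\sum_jm^j(P_0)=\sum_{E_k\subset G}d_k$.

For general $c$, the segment $\{c\}\times(0,1)$ meets exactly $b_k$ walls of $E_k$, and it meets walls only at simple points. The multiplicities of the walls of ratio $q$ along this segment, taken at all levels, thus add up to $\sum_{q_k=q}b_kd_k$. They are nonnegative and locally constant along the walls. It is therefore enough to prove that
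\begin{equation}\label{sum}
\sum_{q_k=q}b_kd_k=0 .
\end{equation}

Let $\Sigma\subset Y$ be the zero scheme of the section of $\cQ$ defined by $d\log h$. On $\Sigma$ we have $d\log h=\lambda\,d\log f$ for a regular function $\lambda$. Taking residues, we see that $\Sigma$ does not meet $\tH$ and that $\lambda=b_k/a_k$ on $\Sigma\cap E_k$. So the projective set
\[
\Sigma_q=\Sigma\cap\bigcup_{q_k=q}E_k
\]
meets no component of $E$ other than those of ratio $q$.

We claim that $\Sigma_q$ is a union of connected components of $\Sigma$. Let $\Sigma'$ be an irreducible component of $\Sigma$ that meets $\Sigma_q$. If $\Sigma'$ lies in a component of $E$, then that component has ratio $q$, and $\Sigma'\subset\Sigma_q$. Otherwise $\Sigma'$ contains an arc centred at a point of $\Sigma_q$ and not contained in $E$. All components of $E$ through that point have ratio $q$. Hence the image $\phi$ of the arc in $X$ satisfies $\ord_\phi(f)=q\ord_\phi(\fm)$. Since $df\wedge dh$ vanishes along $\phi$, this contradicts the hypothesis on $q$. The claim follows.

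Let $z\in A_1(\Sigma)$ be the localized top Chern class of our section \cite[Section 14.1]{Fu}, and let $z_q\in A_1(\Sigma_q)$ be its part on $\Sigma_q$. Localized Chern classes commute with restriction to $E_k$. If $q_k=q$, then $\Sigma\cap E_k\subset\Sigma_q$, and so $\deg(E_k\cdot z_q)=d_k$. The other components of $Z+\tH$ miss $\Sigma_q$. Thus the left side of (\ref{sum}) is $\deg((Z+\tH)\cdot z_q)$. This is zero, because $Z+\tH$ is principal and $\Sigma_q$ is projective.
\end{proof}

From now on $\cU$ is a nonprincipal ultrafilter on $\NN$. A statement holds for \emph{almost all} $i$ if the set of $i$ for which it holds belongs to $\cU$.

\begin{prop}\label{separate}
Let $(f_i)$ be a sequence of germs of dimension $n$. For each $i$, let countably many dense open sets of hyperplanes be given. Then there are an integer $\Lambda\ge1$ and linear forms $h_i$, with $h_i=0$ in all the sets given for $i$, such that the following holds: for every $N$, almost all pairs $(f_i,h_i)$ have no polar quotient in $[\Lambda,N]$.
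\end{prop}

\begin{proof}
Expand each $f_i$ in $\CC[[x]]=\CC[[x_1,\dots,x_n]]$. Let $\KK$ be the ultrapower of $\CC$ with respect to $\cU$. Taking classes coefficient by coefficient defines a surjective ring homomorphism
\[
\prod_i\CC[[x]]\longrightarrow\KK[[x]].
\]
It commutes with partial derivatives, and its kernel consists of the sequences whose orders tend to infinity along $\cU$. Let $F$ be the image of $(f_i)$, and let $J$ be the ideal generated by the partial derivatives of $F$.

We choose constant vector fields $\theta_{1,i},\dots,\theta_{n-1,i}\in\CC^n$, with classes $\theta_1,\dots,\theta_{n-1}\in\KK^n$, one after another. Suppose that the first $l-1$ have been chosen. Let $\fp$ be a minimal prime of $(\theta_1F,\dots,\theta_{l-1}F)$ that does not contain $J$. The vectors $\theta\in\KK^n$ with $\theta F\in\fp$ lie in a hyperplane, which is represented by a sequence of complex hyperplanes. Choose $\theta_{l,i}$ outside the finitely many complex hyperplanes obtained in this way. We also require its entries to be algebraically independent over a countable field over which the earlier vectors and all the open sets given for $i$ are defined.

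Let $h_i$ be a nonzero linear form vanishing on $\theta_{1,i},\dots,\theta_{n-1,i}$. Its hyperplane lies in all the given sets. By induction on $l$, a prime that contains $\theta_1F,\dots,\theta_lF$ and does not contain $J$ has height at least $l$. Consequently only finitely many primes $\fp$ contain $\theta_1F,\dots,\theta_{n-1}F$ and contain neither $J$ nor $F$, and each of them has dimension one. Choose $\Lambda$ so that
\begin{equation}\label{loj}
(x_1,\dots,x_n)^{\Lambda-1}\subset(F)+\fp
\end{equation}
for all of these primes.

Suppose that, for some $N$, almost all $(f_i,h_i)$ have a polar quotient in $[\Lambda,N]$, attained on an arc $\phi_i$. For a sequence $(g_i)$ of power series put
\[
v\bigl((g_i)\bigr)=\lim_\cU\frac{\ord_{\phi_i}(g_i)}{\ord_{\phi_i}(\fm)}\in[0,\infty].
\]
This is a semivaluation. It is infinite on the kernel above, so it descends to $\KK[[x]]$. We have $\min_lv(x_l)=1$ and $\Lambda\le v(F)\le N$. By the chain rule, some partial derivative of $f_i$ has order at most $\ord_{\phi_i}(f_i)$ along $\phi_i$. Hence $v$ is finite on some element of $J$. Finally, $\theta_{l,i}f_i$ vanishes along $\phi_i$, since $df_i\wedge dh_i$ does. The prime $\fp=v^{-1}(\infty)$ therefore satisfies (\ref{loj}). This gives $v(F)\le\Lambda-1$, a contradiction.
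\end{proof}

\section{Key lemmas}\label{keysec}

\begin{ntt}\label{setting}
Fix integers $N\ge\Lambda\ge1$ and $p\ge0$, and let $B=B(n,\Lambda)$. Fix a germ $f$, a $\Lambda$-adapted resolution, a general linear form $h$ and an open interval $W\subset(0,1)$. Throughout this section we assume:
\begin{itemize}
\item[(A)] $(f,h)$ has no polar quotient in $[\Lambda,N]$;
\item[(B)] $W$ contains no rational number with denominator at most $B^2$;
\item[(C)] every element of $\cV_f\cap(p+W)$ is punctual.
\end{itemize}
\end{ntt}

We work in the open rectangle $R=W\times(0,1)$, and picture $c$ as the height and $\sigma$ as the horizontal coordinate. A wall is \emph{steep} if its ratio is less than $\Lambda$, and \emph{flat} if its ratio is finite and at least $\Lambda$. The remaining walls that meet $R$ are horizontal. A \emph{generic} $c\in W$ is one outside a suitable finite set.

\begin{lem}\label{steep}
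The steep walls cut out of $R$ pairwise disjoint segments, each running from the bottom of $R$ to the top. Let $\Gamma$ be one of them, and let $G_\Gamma$ be the reduced sum of the components having $\Gamma$ on a wall. If $E_l$ meets $G_\Gamma$ and is not contained in it, then no wall of $E_l$ meets $\Gamma$. At each level, the multiplicity is the same at all simple points of $\Gamma$.
\end{lem}

\begin{proof}
A wall of $E_k$ meets the lines $\sigma=0$ and $\sigma=1$ at heights in $a_k^{-1}\ZZ$. It meets a nonparallel wall of $E_l$ at a height in $(a_kb_l-a_lb_k)^{-1}\ZZ$. Suppose that $E_k$ has ratio less than $\Lambda$, and that $E_l$ equals or meets a component of ratio less than $\Lambda$. Then these heights have denominators at most $B^2$, so they lie outside $W$ by (B). This proves the assertions about walls. It follows that $\cL(P_0)|_{G_\Gamma}$ does not depend on $P_0\in\Gamma$, which gives the last assertion.
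\end{proof}

Fix a level $j\le p$. Let $s^j$ be the sum of the multiplicities of the steep segments. For generic $c\in W$, let $r^j(c)\ge0$ be the sum of the multiplicities of the flat walls at the points where they cross $\{c\}\times(0,1)$.

Let $P=(c,\sigma)\le P'=(c',\sigma')$ be regular points of $R$. Over $X\smallsetminus\{o\}$ we have $\cL(P)/\cL(P')=\cM_{c,c'}(-\tH)$ and $\pi^*H=\tH$. By (C) and Lemma \ref{sections}, the last two terms of (\ref{left}) vanish there. So $C^j(P,P')$ is supported at $o$. By Proposition \ref{pure} it is a module of finite length placed in degree $j$, and these lengths are additive along chains $P\le P'\le P''$. Any two points of $R$ have a common regular lower bound in $R$. Hence there is a function $\nu^j$ on the regular points of $R$ such that
\[
\nu^j(P')-\nu^j(P)=\text{length of }C^j(P,P')\qquad(P\le P').
\]
This function is locally constant and nondecreasing. Across a wall of finite ratio it increases by the multiplicity.

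For generic $c$, write $\nu^j_0(c)$ and $\nu^j_1(c)$ for the values of $\nu^j(c,\sigma)$ when $\sigma$ is close to $0$ and to $1$. At these points $\cL$ is equal to
\[
\cO_Y(-\lceil cD\rceil-\tH)\qquad\text{and}\qquad h\cdot\cO_Y(-\lceil cD\rceil),
\]
respectively. Thus $\nu^j_0(c')-\nu^j_0(c)$ is the length of the first term of (\ref{left}), and $\nu^j_1(c')-\nu^j_1(c)$ is the length of the middle term of (\ref{right}).

\begin{lem}\label{flux}
For generic $c\in W$,
\begin{equation}\label{flux1}
\nu_1^j(c)-\nu_0^j(c)=s^j+r^j(c).
\end{equation}
If also $c+1/N\in W$, then
\begin{equation}\label{flux2}
r^j(c)\le\nu^j_0(c+1/N)-\nu^j_0(c).
\end{equation}
\end{lem}

\begin{proof}
Equation (\ref{flux1}) is obtained by moving across $R$ at height $c$. Next move along the segment from $(c+1/N,0)$ to $(c,1)$, which for generic $c$ meets walls only at simple points. Along it, the function $a_kc+b_k\sigma$ changes at the rate $b_k-a_k/N$.

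Each steep segment is crossed once, in the direction in which $\nu^j$ increases. Walls with ratio in $[\Lambda,N]$ have multiplicity zero by (A) and Proposition \ref{polar}. Walls of larger ratio, including the horizontal ones, are crossed in the direction in which $\nu^j$ does not increase. Therefore
\[
\nu_1^j(c)-\nu^j_0(c+1/N)\le s^j .
\]
Subtracting this from (\ref{flux1}) gives (\ref{flux2}).
\end{proof}

The first of the two key lemmas passes a gap from $f$ to $f_H$.

\begin{lem}\label{down}
Let $(\beta,\beta')\subset W$. If $\cV_f$ does not meet $p+(\beta,\beta')$, then $\cV_{f_H}$ does not meet $p+\bigl(\beta,\beta'-(p+1)/N\bigr)$.
\end{lem}

\begin{proof}
Put $W_j=(\beta,\beta'-(j+1)/N)$. We prove by induction on $j\le p$ that $K^j_u(f_H)=0$ for $u\in W_j$. This suffices by Proposition \ref{crit}, and it is trivial for $j=-1$.

By hypothesis $K^j_u(f)=0$ for $u\in(\beta,\beta')$. The induction hypothesis and (\ref{left}) show that $\nu_0^j$ is constant on $W_{j-1}$. Then $r^j=0$ on $W_j$ by (\ref{flux2}), and $\nu_1^j$ is constant on $W_j$ by (\ref{flux1}). So the first two terms of (\ref{right}) vanish for generic $c<c'$ in $W_j$, and hence so does $K^j_{c,c'}(f_H)$. Take $c$ and $c'$ close to $u$, on either side of it.
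\end{proof}

The second spreads a short gap of $f$ over the whole interval.

\begin{lem}\label{up}
Suppose that $\cV_{f_H}$ does not meet $p+W$, and that $\cV_f$ misses a subinterval of $p+W$ of length greater than $1/N$. Then $\cV_f$ does not meet $p+W$.
\end{lem}

\begin{proof}
Fix $j\le p$. The last terms of (\ref{left}) and (\ref{right}) vanish for $c<c'$ in $W$, so the first arrows of both triangles are isomorphisms. Hence $\nu^j_1-\nu^j_0$ is constant, and $r^j$ is constant by (\ref{flux1}). On the given subinterval $\nu_0^j$ is constant, so $r^j=0$ by (\ref{flux2}). Thus every flat wall has multiplicity zero at level $j$ throughout $R$.

Let $u\in W$. We must show that $K^j_u(f)=0$. Let $\Gamma_1,\dots,\Gamma_e$ be the steep segments, and let $\Gamma_l$ cross the height $u$ at $(u,\sigma_l)$. Choose $\varepsilon>0$ such that the closed squares of side $2\varepsilon$ centred at these points are disjoint, lie in $R$, and meet only walls that pass through their centres. Choose generic $c<u<c'$ so close to $u$ that $c'-c<\varepsilon$, that $K^j_{c,c'}(f)=K^j_u(f)$, and that $|\sigma-\sigma_l|<\varepsilon$ on $\Gamma_l$ between the heights $c$ and $c'$.

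When $(c,\sigma)$ and $(c',\sigma)$ are regular, put $T(\sigma)=C^j((c,\sigma),(c',\sigma))$. For $\sigma<\sigma'$, the inclusions of the sheaves $\cL$ induce a map $T(\sigma')\to T(\sigma)$. We claim that it is an isomorphism. Its cone is isomorphic to the cone of
\begin{equation}\label{cone}
C^j\bigl((c',\sigma),(c',\sigma')\bigr)\longrightarrow C^j\bigl((c,\sigma),(c,\sigma')\bigr),
\end{equation}
since both come from the same square of inclusions. If the horizontal segments from $\sigma$ to $\sigma'$ at the heights $c$ and $c'$ cross no steep wall, then both sides of (\ref{cone}) have length zero.

It is therefore enough to treat the case $\sigma=\sigma_l-\varepsilon$, $\sigma'=\sigma_l+\varepsilon$. Then both sides of (\ref{cone}) have length equal to the multiplicity of $\Gamma_l$. By Lemma \ref{steep}, a component outside $G_{\Gamma_l}$ with a wall through $(u,\sigma_l)$ is disjoint from $G_{\Gamma_l}$. So each of the two sheaves
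\[
\cL(c',\sigma)/\cL(c',\sigma'),\qquad\cL(c,\sigma)/\cL(c,\sigma')
\]
is the direct sum of a part supported on $G_{\Gamma_l}$ and a part with support disjoint from it. Near $G_{\Gamma_l}$ we have $\cL(c',\sigma)=\cL(c,\sigma)$ and $\cL(c',\sigma')=\cL(c,\sigma')$. Hence (\ref{cone}) is an isomorphism on the first summands. These already account for the whole length, so the second summands contribute zero. This proves the claim.

Take $\sigma$ close to $0$ and $\sigma'$ close to $1$. We obtain a chain of isomorphisms
\[
R\pi_*(\cR^j\otimes\cM_{c,c'})\xrightarrow{\ h\ }T(\sigma')\to T(\sigma)\to K^j_u(f)\to R\pi_*(\cR^j\otimes\cM_{c,c'}),
\]
in which the last two maps come from (\ref{left}) and (\ref{right}). The composite is multiplication by $h\in\fm$ on a module of finite length. That module must be zero, and so $K^j_u(f)=0$.
\end{proof}

\section{Jumping numbers of a sequence of hypersurfaces}

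Let $(A_i)$ be a sequence of closed subsets of $\RR$. Its limit along $\cU$ is the closed set
\[
L=\{\gamma\in\RR\mid\lim_\cU\dist(\gamma,A_i)=0\}.
\]
An open interval is \emph{full} for $(A_i)$ if it is contained in $L$. It is \emph{empty} for $(A_i)$ if it is disjoint from $A_i$ for almost all $i$, and then it is also disjoint from $L$. Both properties pass to subintervals. For $\eta>0$, we call the intervals
\[
(\gamma-\eta,\gamma),\qquad(\gamma,\gamma+\eta),\qquad(\gamma-\eta,\gamma+\eta)
\]
\emph{windows} at $\gamma$, of left, right and central type. Central windows are allowed only when $\gamma$ is irrational. A small enough window of any allowed type contains no rational number with denominator below a given bound.

\begin{defn}
The sequence $(A_i)$ is \emph{tame} along $\cU$ if, at every $\gamma\in\RR$ and for every allowed type, some window is full or empty.
\end{defn}

\begin{lem}\label{tame}
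Suppose that $(A_i)$ converges to $S$ and is tame along every nonprincipal ultrafilter. Then $S$ is a locally finite union of closed intervals with rational endpoints. For every $M$, we have $A_i\cap[0,M]\subset S$ for all but finitely many $i$.
\end{lem}

\begin{proof}
Here $L=S$ for every $\cU$. The left and right windows show that the boundary of $S$ has no accumulation point, and the central windows show that it is rational. This proves the first assertion.

Cover $[0,M]$ by finitely many sets, each consisting of a point $\gamma$ together with a left and a right window at $\gamma$ that are full or empty. The full windows lie in $S$, and almost all $A_i$ avoid the empty ones. Each of the points $\gamma$ either lies in $S$ or is avoided by almost all $A_i$. So $A_i\cap[0,M]\subset S$ for almost all $i$. An infinite set of exceptions would belong to some nonprincipal ultrafilter, so there are only finitely many.
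\end{proof}

\begin{prop}\label{induction}
For every sequence $(f_i)$ of germs of dimension $n$, the sequence $(\cV_{f_i})$ is tame along $\cU$.
\end{prop}

\begin{proof}
Fix $\gamma$ and an allowed type. All windows below are of this type at $\gamma$. Windows among the negative numbers are empty. We may therefore consider only windows of the form $p+W$ with $p\in\NN$ and $W\subset(0,1)$.

We use induction on $n$. If $n=1$, let $m_i$ be the order of $f_i$. By Proposition \ref{crit}, the nonintegral elements of $\cV_{f_i}$ are the nonintegral positive multiples of $1/m_i$. If almost all $m_i$ are equal, small windows are empty. Otherwise $m_i\to\infty$ along $\cU$, and the windows are full.

Let $n\ge2$. Suppose first that every window contains a nonpunctual element of $\cV_{f_i}$ for almost all $i$. Inside one fixed window, let $\alpha_i$ be such an element closest to $\gamma$. Then every window contains almost all $\alpha_i$. Corollary \ref{slice} gives germs $g_i$ of dimension $n-1$ with $\alpha_i\in\cV_{g_i}\smallsetminus\ZZ\subset\cV_{f_i}$. No window is empty for $(\cV_{g_i})$, so by induction some window is full for it. That window is then full for $(\cV_{f_i})$.

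We may thus fix a window $p+W$ such that condition (C) holds for almost all $f_i$. For every $i$ and every $\Lambda$, choose a $\Lambda$-adapted resolution of $f_i$. By Proposition \ref{separate} there are one integer $\Lambda$ and linear forms $h_i$, general for all the resolutions chosen for $f_i$, such that for each $N$ condition (A) holds for almost all $i$. Use the resolutions belonging to this $\Lambda$, and let $f_i'$ be the restriction of $f_i$ to $h_i=0$. Shrink the window so that (B) holds. By induction we may shrink it further so that it is full or empty for $(\cV_{f_i'})$.

Suppose that the window is not full for $(\cV_{f_i})$. Then it contains an interval $p+(\beta,\beta')$ that is disjoint from almost all $\cV_{f_i}$. Choose $N\ge\Lambda$ with $(p+1)/N<\beta'-\beta$. By Lemma \ref{down}, the window is not full for $(\cV_{f_i'})$. Hence it is empty for $(\cV_{f_i'})$, and by Lemma \ref{up} it is empty for $(\cV_{f_i})$.
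\end{proof}

Lemma \ref{tame} and Proposition \ref{induction} together give the following.

\begin{thm}\label{hyp}
Let $(f_i)$ be a sequence of germs of dimension $n$ such that $\cV_{f_i}$ converges to $S$. Then $S$ is a locally finite union of closed intervals with rational endpoints. For every $M$, we have $\cV_{f_i}\cap[0,M]\subset S$ for all but finitely many $i$.
\end{thm}

If $f$ has an isolated critical point, let $\alpha_1(f)\le\alpha_2(f)\le\cdots$ be its spectral numbers, normalized to lie in $(0,n)$. Then $\psi_c$ is supported at $o$ for $0<c<1$, and $K^j_c(f)$ is nonzero exactly when $j+c$ is a spectral number (see \cite{St}, \cite{Sa}). By Proposition \ref{crit}, the nonintegral elements of $\cV_f$ are the nonintegral spectral numbers and their translates by positive integers.

\begin{cor}\label{spec}
Fix $n$ and $k$. The numbers $\alpha_k(f)$, taken over all isolated singularities in $n$ variables with Milnor number at least $k$, satisfy the ascending chain condition and have rational limit points.
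\end{cor}

\begin{proof}
Let distinct values $\alpha_k(f_i)$ converge to $\gamma$. Passing to a subsequence, we may assume that they are not integers and that $\cV_{f_i}$ converges to $S$. Each $\cV_{f_i}$ contains $\alpha_k(f_i)$ and has at most $nk$ elements below it. So $\gamma\in S$ and $S\cap[0,\gamma)$ is finite. Hence $\gamma$ is the left endpoint of a component of $S$, and it is rational. For large $i$ we have $\alpha_k(f_i)\in S$, which forces $\alpha_k(f_i)\ge\gamma$.
\end{proof}

\section{Jumping numbers of a sequence of ideals}

In this section the dimension $n$ is fixed, while the variety and the point may vary with the ideal.

\begin{thm}\label{main}
Let $(\fa_i)$ be a sequence of ideals in dimension $n$ such that $\cH_{\fa_i}$ converges to $S$. Then
\begin{itemize}
\item[i)] $S$ is a locally finite union of closed intervals with rational endpoints;
\item[ii)] $\cH_{\fa_i}\subset S$ for all but finitely many $i$.
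\end{itemize}
\end{thm}

\begin{proof}
Given $\gamma$, choose a positive integer $M>\gamma$, and let $f_i$ be a general linear combination of generators of $\fa_i^M$. By Proposition \ref{basic} ii) and Equation (\ref{VH}),
\[
\cH_{\fa_i}\cap(0,M)=M\cdot\bigl(\cV_{f_i}\cap(0,1)\bigr).
\]
Proposition \ref{induction} provides small full or empty windows at $\gamma/M$. Multiplying them by $M$, we see that $(\cH_{\fa_i})$ is tame along every nonprincipal ultrafilter. Lemma \ref{tame} now gives i), and it gives $\cH_{\fa_i}\cap[0,n+1]\subset S$ for large $i$. By Proposition \ref{basic} i), the sets $\cH_{\fa_i}$ are periodic with period one on $(n-1,\infty)$. The same is then true of $S$, and ii) follows.
\end{proof}

\begin{cor}\label{acc}
For every $k$, the $k$-th jumping numbers of the ideals in dimension $n$ satisfy the ascending chain condition, and their limit points are rational.
\end{cor}

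\begin{proof}
These numbers are at most $n+k-1$ by Proposition \ref{basic} i). Suppose that $\xi_k(\fa_i)\to\gamma$, and pass to a subsequence such that $\cH_{\fa_i}$ converges to $S$. Then $\gamma\in S$, and $S$ has at most $k-1$ points below $\gamma$. So $\gamma$ is the left endpoint of a component of $S$, and it is rational. By Theorem \ref{main} ii), $\xi_k(\fa_i)\ge\gamma$ for large $i$.
\end{proof}

\begin{rem}
In \cite[Section 6]{J} the jumping numbers are described as thresholds $\inf\{c\mid\cJ(\fa^c)\not\supset\fb\}$ with respect to a second ideal $\fb$. If $\fb$ has colength at most $k$, this threshold is one of $\xi_1,\dots,\xi_{k+1}$. Hence these thresholds satisfy the ascending chain condition when $\fa$ is arbitrary and $\fb$ has bounded colength.
\end{rem}

\begin{cor}\label{dcc}
Let $\beta<\gamma$ be real numbers.
\begin{itemize}
\item[i)] There is an $\varepsilon>0$, depending only on $n$, $\beta$ and $\gamma$, such that an ideal with no jumping number in $[\beta+\varepsilon,\gamma-\varepsilon]$ has none in $(\beta,\gamma)$.
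\item[ii)] The numbers $\max\{\xi\in\cH_\fa\mid\xi<\gamma\}$ satisfy the descending chain condition, where $\fa$ ranges over the ideals in dimension $n$ with $\xi_1(\fa)<\gamma$.
\end{itemize}
\end{cor}

\begin{proof}
If i) fails, choose a counterexample $\fa_i$ for $\varepsilon=1/i$, and pass to a subsequence such that $\cH_{\fa_i}$ converges. The limit is disjoint from $(\beta,\gamma)$, although every $\cH_{\fa_i}$ meets this interval. This contradicts Theorem \ref{main} ii). A strictly decreasing sequence in ii) would contradict i), with $\beta$ equal to its limit.
\end{proof}

\begin{cor}\label{denom}
For every $\delta>0$ there is a positive integer $d=d(n,\delta)$ with the following property. If a jumping number $\xi$ of an ideal in dimension $n$ is at distance at least $\delta$ from all its other jumping numbers, then $d\xi\in\ZZ$. In particular, the ideals with $\xi_2-\xi_1\ge\delta$ have only finitely many log canonical thresholds.
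\end{cor}

\begin{proof}
We may assume $\delta\le1$. By periodicity it suffices to show that only finitely many such $\xi$ occur in $(0,n+1]$. Otherwise there are distinct such numbers $\zeta_i\in\cH_{\fa_i}$ converging to some $\gamma$, and we may assume that $\cH_{\fa_i}$ converges to $S$. Then $\gamma$ is an isolated point of $S$. Theorem \ref{main} ii) gives $\zeta_i=\gamma$ for large $i$, a contradiction.
\end{proof}

For ideals of finite colength, the limit has the shape seen in the introduction.

\begin{cor}\label{primary}
Suppose, in Theorem \ref{main}, that all $\fa_i$ have finite colength. Then either $S$ is discrete and $\cH_{\fa_i}=S$ for large $i$, or $S$ is the union of a finite set and a half-line $[\gamma,\infty)$.
\end{cor}

\begin{proof}
If $S$ is discrete, Theorem \ref{main} ii) and convergence give $\cH_{\fa_i}\cap[0,n+1]=S\cap[0,n+1]$ for large $i$. Periodicity then gives $\cH_{\fa_i}=S$. For the other case it is enough to show that $S\cap[0,\beta)$ is finite whenever $\beta>0$ and an interval $[\beta,\beta+\delta]$ with $\delta>0$ is disjoint from $S$.

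Let $\fa=\fa_i$ with $i$ large, so that $I:=\cJ(\fa^\beta)=\cJ(\fa^{\beta+\delta})$. Suppose that $\fm^e\not\subset I$. As $I$ has finite colength, there is a $g\in\fm^e\smallsetminus I$ with $\fm g\subset I$. By the definition of multiplier ideals, some divisorial valuation $v$, with log discrepancy $A(v)$, satisfies
\[
v(g)+A(v)\le\beta v(\fa),\qquad v(\fm)+v(g)+A(v)>(\beta+\delta)v(\fa).
\]
Then $v(\fm)>\delta v(\fa)$ and $e\,v(\fm)<\beta v(\fa)$, whence $e<\beta/\delta$. So the colength of $I$ is bounded independently of $i$. This bounds the number of jumping numbers below $\beta$, and $S\cap[0,\beta)$ is finite.
\end{proof}

\begin{exmp}
Without the assumption of finite colength, the limit can have infinitely many components of positive length. The jumping numbers of the plane curve $x^2+y^i=0$ are the numbers $1$ and $1/2+l/i$ with $1\le l<i/2$, together with their translates by positive integers. They converge to
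\[
[1/2,1]\cup[3/2,2]\cup[5/2,3]\cup\cdots .
\]
\end{exmp}

\begin{exmp}
Both assertions of Theorem \ref{main} fail if the dimension is unbounded. The ideal $\fm^d$ in dimension $n$ has the jumping numbers $l/d$ with $l\ge n$. Let $n/d$ increase to an irrational number $\gamma$. The limit is then $[\gamma,\infty)$, and it contains no member of the sequence.
\end{exmp}

\end{document}
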